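\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb}
\usepackage{enumerate}
\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{rem}[equation]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\DL}{\mathrm{DL}}

\begin{document}

\title{Regular maps and the rank of nonpositively curved spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A map between graphs of bounded degree is regular if it is Lipschitz and its fibers have bounded cardinality. Every coarse embedding is regular. We prove that the rank of symmetric spaces of noncompact type and of thick Euclidean buildings is monotone under regular maps. More precisely, if $X\times\R^a$ maps regularly to $X'\times\R^{a'}$, then either $X$ has smaller rank than $X'$, or the ranks agree and $a\leq a'$. The domain may also be any lattice in a semisimple Lie group or a product of groups of exponential growth, and the target may be any proper cocompact CAT(0) space or a mapping class group. We further show that a single horosphere in a product of $k\geq 2$ trees forces the target to have rank at least $k$.
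\end{abstract}

\maketitle

\section{Introduction and main results}\label{sec-1}

The rank of a symmetric space or a Euclidean building is the largest dimension of a flat. It is monotone under quasi-isometric embeddings, see \cite{Kl,KL}. This fails for coarse embeddings, since $\R^n$ is a horosphere in $\HH^{n+1}$. Fisher and Whyte \cite{FW} asked whether monotonicity persists when the domain has no Euclidean factor.

By a {\it model space} we mean a product of a symmetric space of noncompact type and a thick Euclidean building of bounded geometry with cocompact affine Weyl group. One of the two factors may be absent. Bensaid answered the question by using homological filling functions.

\begin{thm}\label{t-B}$($\cite{Be}$)$
If a model space $X$ embeds coarsely in a model space $X'$, then $\rk X\leq\rk X'$.
\end{thm}

Bensaid also treated proper cocompact CAT(0) spaces and mapping class groups as targets. For symmetric spaces and buildings as targets, he allowed a Euclidean factor of dimension one in the domain.

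A larger class of maps was studied by Benjamini, Schramm and Tim\'ar \cite{BST}. A map between graphs of bounded degree is {\it regular} if it is Lipschitz and its fibers have bounded cardinality. Such a map may identify points that are arbitrarily far apart, as $t\mapsto|t|$ does on $\Z$. Thus there is no lower control on distances, and arguments that transport fillings back from the target do not apply directly.

Hume, Mackay and Tessera \cite{HMT} used Poincar\'e profiles to show that a symmetric space of noncompact type and higher rank has no regular map to the product of a rank one symmetric space and a Euclidean space. They also showed that, among products of the latter kind, the dimension of the Euclidean factor is monotone. These profiles do not distinguish between ranks greater than one. Hume \cite{Hu} found higher dimensional obstructions, which we recall below, but these restrict the dimension of the target as well as its rank. To our knowledge, it has remained open whether rank is monotone under regular maps, and even whether $\HH^2\times\HH^2\times\HH^2$ maps regularly to some $\HH^p\times\HH^q$.

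Our first result solves this problem, with arbitrary Euclidean factors on both sides.

\begin{thm}\label{t-1}
Let $X$ and $X'$ be model spaces and let $a,a'\geq0$ be integers. If there is a regular map $X\times\R^a\to X'\times\R^{a'}$, then either
$$\rk X<\rk X',\qquad\text{or}\qquad \rk X=\rk X'\ \text{ and }\ a\leq a'.$$
\end{thm}

\begin{rem}
No bound on $a$ in terms of $a'$ and the ranks is possible in the first alternative, because $X\times\R^a$ embeds coarsely in $X\times\HH^{a+1}$. As far as we know, the full inequality $a\leq a'$ in the second alternative is new in higher rank even for coarse embeddings.
\end{rem}

We deduce Theorem \ref{t-1} from a more general statement. All graphs in this paper are connected and have bounded degree. For a graph $Y$, let $\rk Y$ be the supremum of the topological dimensions of compact subsets of its asymptotic cones. We call $Y$ {\it asymptotically contractible} if its asymptotic cones are linearly locally contractible. Model spaces and proper cocompact CAT(0) spaces have this property, and for them $\rk$ is the usual rank. Details and further examples are in Subsection \ref{sub-rank}.

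\begin{thm}\label{t-2}
Let $\Gamma=\Gamma_1\times\dots\times\Gamma_m$ and $k=k_1+\dots+k_m$, where for each $i$ either
\begin{enumerate}[{\rm (i)}]
\item $\Gamma_i$ is a finitely generated group of exponential growth and $k_i=1$, or
\item $\Gamma_i$ is a lattice in a connected semisimple Lie group of real rank $k_i\geq 1$, with finite center and no compact factors.
\end{enumerate}
Let $N$, $Y$ and $D$ be graphs, where $D$ has subexponential growth, and suppose that $f=(\varphi,\psi):\Gamma\times N\to Y\times D$ is regular. Then the following hold.
\begin{enumerate}[{\rm (1)}]
\item Some asymptotic cone of $Y$ contains a bilipschitz copy of $\R^k$. In particular, $\rk Y\geq k$.
\item If $Y$ is asymptotically contractible and $\rk Y=k$, then
$$\sup_{x\in\Gamma}\diam\varphi(\{x\}\times N)<\infty,$$
and $\psi(x,\cdot):N\to D$ is regular for every $x\in\Gamma$.
\end{enumerate}
\end{thm}

The lattices need not be cocompact. Since a lattice maps regularly to its symmetric space, real rank is monotone under regular maps between lattices. For example, $\mathrm{SL}_n(\Z)$ has no regular map, and hence no coarse embedding, into a proper cocompact CAT(0) space of rank less than $n-1$.

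Our last theorem shows that a much smaller space already detects the rank. Let $T$ be the $3$-regular tree and let $b:T\to\Z$ be a Busemann function. For $k\geq2$, the horosphere
$$\DL_k=\{(x_1,\dots,x_k)\in T^k\;|\;b(x_1)+\dots+b(x_k)=0\}$$
carries a natural graph structure and is called the {\it horocyclic product} of $k$ trees \cite{BNW}. The Diestel--Leader graph $\DL_2$ is the test space for the dichotomy in \cite{HMT}. Hume \cite{Hu} proved that $\DL_k$ has no regular map to $(\HH^2)^{k-2}\times H\times D$, where $H$ is a hyperbolic graph and $D$ is doubling. He also excluded symmetric spaces whose factor $X$ of noncompact type satisfies $\dim X-\rk X<k$. Since $\dim X\geq 2\rk X$, both statements are contained in the following one.

\begin{thm}\label{t-3}
Let $k\geq2$, let $Y$ be an asymptotically contractible graph, and let $D$ be a graph of subexponential growth. If there is a regular map $\DL_k\to Y\times D$, then $\rk Y\geq k$.
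\end{thm}

This is sharp for every model space.

\begin{cor}\label{c-1}
Let $X$ be a model space, let $D$ be a graph of subexponential growth, and let $k\geq2$. Then $\DL_k$ maps regularly to $X\times D$ if and only if $\rk X\geq k$.
\end{cor}

The proofs rest on one principle: on a suitably chosen random flat, a regular map is bilipschitz at large scales. Counting arguments which produce undistorted pairs of points from exponential growth were used for coarse embeddings by Hume and Sisto \cite{HS} and by Bensaid \cite{Be}. Here randomness separates all pairs of points of a flat at once, and this replaces the missing lower control on distances.

Section \ref{sec-2} contains the definitions and two topological lemmas. We construct random flats in Section \ref{sec-3} and prove Theorems \ref{t-2} and \ref{t-1} in Section \ref{sec-4}. Horospheres are treated in Section \ref{sec-5}, where we prove Theorem \ref{t-3} and Corollary \ref{c-1}.

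\section{Preliminaries}\label{sec-2}

\subsection{Notation}
We identify a graph with its vertex set, equipped with the path metric $d$, and a finitely generated group with a Cayley graph. Products carry the sum metric. Closed balls are denoted by $B(x,r)$, and
$$V_X(r)=\sup_{x\in X}\#B(x,r).$$
For every graph $X$ there is $v>0$ such that $V_X(r)\leq e^{vr}$ for all $r\geq0$. We say that $X$ has {\it subexponential growth} if $r^{-1}\log V_X(r)\to0$ as $r\to\infty$. A graph may consist of one vertex.

For a relation $E\subset X\times X$, we let $\deg E$ be the supremum of the cardinalities of the sets $\{y\;|\;(x,y)\in E\}$ and $\{y\;|\;(y,x)\in E\}$ over all $x\in X$. Transposing $E$ does not change its degree.

\subsection{Regular maps}
A map between graphs is {\it $L$-regular} if it is $L$-Lipschitz and each fiber has at most $L$ points. Compositions and products of regular maps are regular. Coarse embeddings between graphs, and in particular quasi-isometric embeddings, are regular.

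Model spaces and proper cocompact geodesic spaces are quasi-isometric to graphs. By a regular map between such spaces we mean a regular map between the corresponding graphs. Its existence does not depend on the choice of graphs.

Bensaid and Nguyen, extending a construction in \cite{FW}, proved the following. A symmetric space of noncompact type and rank $k$ contains a quasi-isometrically embedded copy of $(\HH^2)^k$. A thick Euclidean building of rank $k$ with cocompact affine Weyl group contains a bilipschitz copy of $T^k$. As $T$ embeds quasi-isometrically in $\HH^2$, we may record this as follows.

\begin{lem}\label{l-BN}$($\cite{BN}$)$
If $X$ is a model space of rank $k$, then there is a regular map $T^k\to X$.
\end{lem}

\subsection{Asymptotic cones and rank}\label{sub-rank}
Let $Y$ be a metric space, let $y_n\in Y$, let $\lambda_n\to\infty$, and let $\omega$ be a nonprincipal ultrafilter. The {\it asymptotic cone} $\mathrm{Cone}_\omega(Y,y_n,\lambda_n)$ consists of the sequences $(z_n)$ with $d(z_n,y_n)=O(\lambda_n)$, equipped with the pseudometric $\lim_\omega d(z_n,z_n')/\lambda_n$, where points at distance zero are identified. It is a complete metric space. We write $[z_n]$ for the class of $(z_n)$.

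\begin{defn}
The {\it rank} $\rk Y$ is the supremum of the covering dimensions of compact subsets of asymptotic cones of $Y$. The space $Y$ is {\it asymptotically contractible} if for each asymptotic cone $Z$ of $Y$ there is $A\geq1$ such that every ball $B(z,r)\subset Z$ contracts to a point inside $B(z,Ar)$.
\end{defn}

Both notions are quasi-isometry invariants. A product of two asymptotically contractible spaces is asymptotically contractible, and $\rk(Y\times Y')\leq\rk Y+\rk Y'$.

CAT(0) spaces are asymptotically contractible, since their cones are CAT(0). For proper cocompact CAT(0) spaces and for model spaces, $\rk$ equals the largest dimension of a flat, by \cite[Theorems A and C]{Kl} and \cite[Section 5]{KL}. Hyperbolic graphs are asymptotically contractible and have rank at most one, since their cones are $\R$-trees.

The mapping class group of a surface of genus $g$ with $p$ punctures has rank $3g-3+p$ when this number is positive \cite{BM}. It is quasi-isometric to an injective metric space \cite{HHP}. Such a space has a conical geodesic bicombing \cite{La}, which passes to its cones, so these groups are also asymptotically contractible.

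The next two lemmas are standard. We use them to compare top dimensional flats in a cone, in the manner of Kleiner and Leeb \cite{KL}.

\begin{lem}\label{l-dim}
Let $Z$ be an asymptotic cone of an asymptotically contractible space $Y$, and let $\Phi:S^m\to Z$ be continuous, where $m\geq1$. Suppose that there is a nonempty open set $U\subset S^m$ such that $\Phi^{-1}(\Phi(p))=\{p\}$ for all $p\in U$. Then $\rk Y\geq m+1$.
\end{lem}

\begin{proof}
Choose a map $q:S^m\to S^m$ of degree one which is constant outside $U$. Then $q$ is constant on the fibers of $\Phi$. Since $\Phi$ is a quotient map onto its image, $q=q'\circ\Phi$ for a continuous map $q':\Phi(S^m)\to S^m$.

The set $\Phi(S^m)$ lies in a ball, so $\Phi$ extends continuously to the closed unit ball of $\R^{m+1}$. Let $K$ be the compact image of this extension. If $\dim K\leq m$, then every map from a closed subset of $K$ to $S^m$ extends to $K$, see \cite[Theorem VI.4]{HW}. Applying this to $q'$ shows that $q$ is null-homotopic, which is false. Hence $\dim K\geq m+1$.
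\end{proof}

\begin{lem}\label{l-hom}
Let $Z$ be as in Lemma \ref{l-dim} and let $m\geq0$. There is $A'=A'(Z,m)$ with the following property. Any two continuous maps $u_0,u_1:S^m\to Z$ with $\sup_p d(u_0(p),u_1(p))\leq1$ are homotopic inside the closed $A'$-neighborhood of $u_0(S^m)$.
\end{lem}

\begin{proof}
Triangulate $S^m$ so that $\diam u_0(\tau)\leq1$ for every simplex $\tau$. Put $r_{-1}=1$ and $r_j=2A(r_{j-1}+1)$. By induction on $j=\dim\tau$, we define the homotopy on $\tau\times[0,1]$ so that its image has diameter at most $r_j$.

At stage $j$ the homotopy is already defined on the boundary of this cell. The image of the boundary lies in $B(z,r_{j-1}+1)$ for any $z\in u_0(\tau)$. Hence the map extends to the cell with values in $B(z,A(r_{j-1}+1))$, as required. We may take $A'=r_m$.
\end{proof}

\section{Random flats}\label{sec-3}

\subsection{Spreading}
A {\it random map} $\sigma:P\to X$ is a family of $X$-valued random variables $\sigma(p)$, $p\in P$, on a common probability space.

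\begin{defn}\label{d-spread}
Let $(P,\rho)$ be a separable metric space with a base point $p_0$. We say that $P$ {\it spreads in} a graph $X$ if there are $C,c>0$ with the following property. For all sequences $x_n\in X$ and $\lambda_n\to\infty$, there are random maps $\sigma_n:P\to X$ such that, as $n\to\infty$,
\begin{enumerate}[(S-1)]
\item $d(\sigma_n(p_0),x_n)/\lambda_n\to0$ in probability;
\item $\PP\big[d(\sigma_n(p),\sigma_n(q))>C\lambda_n\rho(p,q)\big]\to0$ for all $p\neq q$;
\item for all $p\neq q$,
$$\sup\Big\{\PP\big[(\sigma_n(p),\sigma_n(q))\in E\big]\;\Big|\;E\subset X\times X,\ \deg E\leq e^{c\lambda_n\rho(p,q)}\Big\}\to0.$$
\end{enumerate}
\end{defn}

No uniformity in $p$ and $q$ is required. The property is unaffected by a bilipschitz change of $\rho$. For $P=\R^k$ we take $p_0=0$ and any norm.

\begin{lem}\label{l-prod}
\begin{enumerate}[{\rm (1)}]
\item If $P$ spreads in $X$, then it spreads in every graph quasi-isometric to $X$.
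\item If $P_i$ spreads in $X_i$ for $i=1,2$, then $P_1\times P_2$ spreads in $X_1\times X_2$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) A quasi-isometry $F:X\to X'$ is $L$-regular for some $L$. Given $x_n'\in X'$, choose $x_n\in X$ with $d(F(x_n),x_n')$ bounded, and consider $F\circ\sigma_n$. The preimage of a relation $E$ under $F\times F$ has degree at most $L\deg E$. So the three conditions hold with the constants $LC$ and $c/2$.

(2) Let $\sigma_n=\sigma_n^1\times\sigma_n^2$ with independent factors, and put $C=\max\{C_1,C_2\}$ and $c=\frac12\min\{c_1,c_2\}$. Conditions (S-1) and (S-2) are immediate.

For (S-3), let $p=(p_1,p_2)$ and $q=(q_1,q_2)$ be distinct. We may assume that $\rho_1(p_1,q_1)\geq\rho(p,q)/2$. Condition on $\sigma_n^2(p_2)=y$ and $\sigma_n^2(q_2)=y'$. The relation
$$\{(x,x')\in X_1\times X_1\;|\;((x,y),(x',y'))\in E\}$$
has degree at most $\deg E\leq e^{c_1\lambda_n\rho_1(p_1,q_1)}$. By (S-3) for $\sigma_n^1$, the conditional probability tends to zero uniformly in $y$, $y'$ and $E$.
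\end{proof}

\subsection{Groups of exponential growth}
We use lexicographically least geodesics, as Lyons did in \cite{Ly}. For the facts on entropy, see \cite{Wa}.

\begin{lem}\label{l-exp}
The line $\R$ spreads in every finitely generated group $\Gamma$ of exponential growth.
\end{lem}

\begin{proof}
Order a finite symmetric generating set $\mathcal A$. Call a word {\it normal} if it is lexicographically least among the shortest words representing the same element. Subwords of normal words are normal, and distinct normal words represent distinct elements. The number $s_n$ of normal words of length $n$ is submultiplicative, and $h_0=\lim n^{-1}\log s_n$ is positive.

Let $\Sigma_m\subset\mathcal A^{\Z}$ consist of the sequences all of whose subwords of length $m$ are normal. This is a subshift of finite type. Its entropy is the exponential growth rate of the number of finite paths in its defining graph, and so is at least $h_0$. Thus, for each $n$, at least $e^{h_0n}$ words of length $n$ occur in $\Sigma_m$. By compactness, the same holds for the decreasing intersection $\Sigma=\bigcap_m\Sigma_m$. The variational principle now gives a stationary ergodic process $(w_i)_{i\in\Z}$ with trajectories in $\Sigma$ and entropy $h>0$.

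Given $x_n$ and $\lambda_n$, define $\gamma:\Z\to\Gamma$ by $\gamma(0)=x_n$ and $\gamma(i)=\gamma(i-1)w_i$, and set
$$\sigma_n(p)=\gamma(\lfloor\lambda_np\rfloor).$$
Then (S-1) holds, and (S-2) holds with $C=2$.

Let $\mathcal F_i$ be the $\sigma$-algebra generated by the $w_m$ with $m\leq i$. For $i<j$, let $\nu_{i,j}$ be the conditional law of the word $w_{i+1}\cdots w_j$ given $\mathcal F_i$, and put
$$I_{i,j}=-\log\nu_{i,j}(w_{i+1}\cdots w_j)=\sum_{m=i}^{j-1}I_{m,m+1}.$$
The summands form a stationary ergodic sequence with mean $h$. Hence the number
$$\varepsilon(j-i)=\PP\big[I_{i,j}<h(j-i)/2\big]$$
depends only on $j-i$, and it tends to zero as $j-i\to\infty$ by the ergodic theorem.

Let $l<j$ be integers and let $E\subset\Gamma\times\Gamma$. We consider two cases.

\emph{Case 1.} At least half of the interval $[l,j]$ lies in $[0,\infty)$. Put $i=\max\{l,0\}$, so that $j-i\geq(j-l)/2$. Both $\gamma(l)$ and $\gamma(i)$ are $\mathcal F_i$-measurable, and $\gamma(j)=\gamma(i)w_{i+1}\cdots w_j$. Given $\mathcal F_i$, the event $(\gamma(l),\gamma(j))\in E$ therefore confines $w_{i+1}\cdots w_j$ to a set of at most $\deg E$ normal words. Separating the words with $\nu_{i,j}$-mass greater than $e^{-h(j-i)/2}$ from the others, we obtain
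\begin{equation}\label{e-ent}
\PP\big[(\gamma(l),\gamma(j))\in E\big]\leq\varepsilon(j-i)+e^{-h(j-l)/4}\deg E.
\end{equation}

\emph{Case 2.} At least half of $[l,j]$ lies in $(-\infty,0]$. Put $i=\min\{j,0\}$. The letters $w_m$ with $m>i$ determine $\gamma(i)$ and $\gamma(j)$, and $\gamma(l)=\gamma(i)(w_{l+1}\cdots w_i)^{-1}$. The reversed process is ergodic and has entropy $h$. So \eqref{e-ent} holds with its first term replaced by $\varepsilon'(i-l)$, where $\varepsilon'$ is the corresponding function for the reversed process.

For $p<q$, we apply these estimates with $l=\lfloor\lambda_np\rfloor$ and $j=\lfloor\lambda_nq\rfloor$. This gives (S-3) with $c=h/8$. The case $p>q$ follows by transposing $E$.
\end{proof}

\subsection{Lattices}
Let $G$ be a connected semisimple Lie group of real rank $k\geq1$, with finite center and no compact factors. Let $S=G/K$ be its symmetric space, with base point $o$. A lattice $\Gamma<G$ is finitely generated and nonamenable. We call it {\it undistorted} if $\gamma\mapsto\gamma o$ is a quasi-isometric embedding.

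A typical flat of $S$ spends most of its time near $\Gamma o$. This fact is central to the work of Eskin \cite{Es} and Dru\c{t}u \cite{Dr}. We need only its simplest form, which is \eqref{e-cusp} below.

\begin{lem}\label{l-lat}
The space $\R^k$ spreads in every lattice $\Gamma<G$.
\end{lem}

\begin{proof}
Up to a finite kernel and finite index, $\Gamma$ is a product of irreducible lattices in groups whose ranks add up to $k$, see \cite[Theorem 5.22]{Ra}. Lemma \ref{l-exp} applies to the factors of rank one. Irreducible lattices of rank at least two are undistorted, by the theorem of Lubotzky, Mozes and Raghunathan \cite{LMR}. In view of Lemma \ref{l-prod}, we may therefore assume that $\Gamma$ is undistorted. After a left translation, we may also assume that each $x_n$ is the identity.

Identify $\R^k$ with a Cartan subspace $\mathfrak a$, so that $H\mapsto\exp(H)o$ is an isometric embedding. For $z\in S$, put $\delta(z)=d(z,\Gamma o)$, and choose a Borel map $\pi:S\to\Gamma$ with $d(z,\pi(z)o)=\delta(z)$. Fix a compact neighborhood $U$ of the identity in $G$. Let $g$ be uniformly distributed in $U$ with respect to the Haar measure $\vol$, which is invariant on both sides. We define
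$$\sigma_n(H)=\pi\big(g\exp(\lambda_nH)o\big).$$

The law of $\Gamma g$ is at most a constant multiple of the finite invariant measure on $\Gamma\backslash G$, because $\Gamma\cap UU^{-1}$ is finite. Right translations preserve that measure, and $\Gamma g\mapsto\delta(go)$ is a finite function on $\Gamma\backslash G$. Hence
\begin{equation}\label{e-cusp}
\theta(R):=\sup_{g'\in G}\PP\big[\delta(gg'o)>R\big]\to0\quad\text{as }R\to\infty.
\end{equation}
Condition (S-1) holds since $U$ is compact. Condition (S-2) follows from \eqref{e-cusp} with $R=\sqrt{\lambda_n}$, since $\Gamma$ is undistorted.

It remains to prove (S-3). The restricted roots span $\mathfrak a^*$, so there is $c>0$ such that $\max_\alpha|\alpha(H)|\geq4c|H|$ for all $H\in\mathfrak a$. Put $m_\alpha(H)=\max\{0,-\alpha(H)\}$, and note that $\alpha=m_{-\alpha}-m_\alpha$. Fix $H\neq H'$. After interchanging them if necessary, we find a root $\alpha$ such that
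$$m_\alpha(H')-m_\alpha(H)\geq2c|H-H'|.$$
Write $\lambda=\lambda_n$, $m=\lambda m_\alpha(H)$ and $m'=\lambda m_\alpha(H')$. Then $m'>m\geq0$, $\alpha(\lambda H')=-m'$ and $\alpha(\lambda H)\geq-m$. For $g\in G$, put
$$z(g)=g\exp(\lambda H)o\quad\text{and}\quad z'(g)=g\exp(\lambda H')o.$$

Choose a nonzero vector $\xi$ in the root space of $\alpha$. Let $Q=\exp([0,1]\xi)$ and $r_0=\max_{u\in Q}d(uo,o)$, and set
$$J=\lfloor e^{m'-m}\rfloor,\qquad u_j=\exp(je^{-m'}\xi)\in Q\quad(1\leq j\leq J).$$
For every $H''\in\mathfrak a$ we have $\exp(t\xi)\exp(H'')=\exp(H'')\exp(te^{-\alpha(H'')}\xi)$. It follows that
\begin{equation}\label{e-root}
d(z(gu_j),z(g))\leq r_0\quad\text{and}\quad z'(gu_j)=g\exp(\lambda H')\exp(j\xi)o.
\end{equation}

Fix $R>0$ and $E\subset\Gamma\times\Gamma$, and consider the set
$$W=\big\{g\in U\;\big|\;\delta(z(g))\leq R,\ \delta(z'(g))\leq R,\ (\pi(z(g)),\pi(z'(g)))\in E\big\}.$$

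\emph{Claim.} There is $M$, independent of $n$ and $E$, such that for every $g\in G$ at most $M\deg E$ indices $j$ satisfy $gu_j\in W$.

If $gu_j\in W$, then $\pi(z(gu_j))o$ lies within $R+r_0$ of $z(g)$, by \eqref{e-root}. So $\pi(z(gu_j))$ takes at most
$$M_1=\#\{\gamma\in\Gamma\;|\;d(\gamma o,o)\leq2(R+r_0)\}$$
values on these indices, and $\pi(z'(gu_j))$ takes at most $M_1\deg E$ values. If two such indices $j$ and $j'$ give the same value of the latter, then $d(\exp((j-j')\xi)o,o)\leq2R$, again by \eqref{e-root}. The map $t\mapsto\exp(t\xi)o$ is proper by the Iwasawa decomposition. Thus $|j-j'|$ is bounded in terms of $R$ and $\xi$, and the claim follows.

Integrating the claim over $g$, we get
$$J\vol(W)=\sum_{j=1}^J\vol(Wu_j^{-1})\leq M\vol(UQ^{-1})\deg E.$$
If $\deg E\leq e^{c\lambda_n|H-H'|}$, then $J^{-1}\deg E\leq2e^{-c\lambda_n|H-H'|}$. Hence the upper limit of the supremum in (S-3) is at most $2\theta(R)$. Letting $R\to\infty$ completes the proof.
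\end{proof}

\section{Monotonicity of the rank}\label{sec-4}

In this section we prove Theorems \ref{t-2} and \ref{t-1}.

\medskip
\noindent\textbf{Outline of the proof.} The pairs of points which a regular map brings unusually close together form a relation of small degree. A random flat avoids this relation by (S-3), and so it gives a bilipschitz flat in a cone of $Y$. For the second assertion of Theorem \ref{t-2}, we apply two slices $f(\cdot,s)$ and $f(\cdot,t)$ to the same random flat. If their $Y$-components are far apart, we obtain two distinct flats at finite distance from each other. They bound a set of dimension at least $k+1$.

\subsection{Passing to the cone}

\begin{lem}\label{l-main}
Suppose that $(P,\rho,p_0)$ spreads in $X$. Let $Y$ and $D$ be graphs, where $D$ has subexponential growth. Let $x_n\in X$ and $\lambda_n\to\infty$, and let
$$f_n^i=(\varphi_n^i,\psi_n^i):X\to Y\times D\qquad(i=0,1)$$
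be $L$-regular maps such that $d(\varphi_n^0(x),\varphi_n^1(x))\leq\lambda_n$ for all $x\in X$. Put $Z=\mathrm{Cone}_\omega(Y,\varphi_n^0(x_n),\lambda_n)$. Then there are $\eta,\Lambda>0$ and $\Lambda$-Lipschitz maps $u_0,u_1:P\to Z$ such that
\begin{enumerate}[{\rm (1)}]
\item $u_i(p_0)=[\varphi_n^i(x_n)]$ for $i=0,1$;
\item $d(u_0(p),u_1(p))\leq1$ for all $p\in P$;
\item $d(u_i(p),u_j(q))\geq\eta\rho(p,q)$ for all $p,q\in P$ and $i,j\in\{0,1\}$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $C$, $c$ and $\sigma_n$ be as in Definition \ref{d-spread}. Choose $v>0$ with $V_Y(r)\leq e^{vr}$ for all $r\geq 0$, and put $\eta=c/(2v)$ and $\Lambda=LC$.

Fix $p\neq q$ and write $r_n=\lambda_n\rho(p,q)$. Consider the symmetric relation
$$E_n=\Big\{(x,x')\;\Big|\;d(x,x')\leq Cr_n\ \text{ and }\ \min_{i,j}d\big(\varphi_n^i(x),\varphi_n^j(x')\big)\leq\eta r_n\Big\}.$$
If $(x,x')\in E_n$, then for some $i$ and $j$,
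$$f_n^j(x')\in B\big(\varphi_n^i(x),\eta r_n\big)\times B\big(\psi_n^j(x),LCr_n\big).$$
The fibers of $f_n^j$ have at most $L$ points, and $D$ has subexponential growth. Hence, for all large $n$,
$$\deg E_n\leq4L\,e^{cr_n/2}\,V_D(LCr_n)\leq e^{cr_n}.$$
By (S-2) and (S-3), with probability tending to one we have
\begin{equation}\label{e-good}
d(\sigma_n(p),\sigma_n(q))\leq Cr_n\quad\text{and}\quad\min_{i,j}d\big(\varphi_n^i(\sigma_n(p)),\varphi_n^j(\sigma_n(q))\big)>\eta r_n.
\end{equation}

Let $P_1\subset P_2\subset\cdots$ be finite sets which contain $p_0$ and whose union $P_\infty$ is dense in $P$. There are integers $n_1<n_2<\cdots$ such that, for $n\geq n_m$, the following event has positive probability: \eqref{e-good} holds for all distinct $p,q\in P_m$, and $d(\sigma_n(p_0),x_n)\leq\lambda_n/m$. For $n_m\leq n<n_{m+1}$, let $s_n$ be a realization of $\sigma_n$ in this event. For $n<n_1$, take any realization.

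For $p\in P_\infty$, define $u_i(p)=[\varphi_n^i(s_n(p))]$. By \eqref{e-good} and the choice of $s_n(p_0)$, these are points of $Z$, the maps $u_i$ are $\Lambda$-Lipschitz, and (1)--(3) hold on $P_\infty$. Since $Z$ is complete, the maps extend to $P$ with the same properties.
\end{proof}

\subsection{Proof of Theorem \ref{t-2}}
By Lemmas \ref{l-prod}, \ref{l-exp} and \ref{l-lat}, the Euclidean space $\R^k$ spreads in $\Gamma$. Suppose that $f$ is $L$-regular. Then each slice $f(\cdot,t):\Gamma\to Y\times D$ is $L$-regular. Lemma \ref{l-main}, applied with $f_n^0=f_n^1=f(\cdot,t)$ for a fixed $t\in N$, gives a bilipschitz embedding of $\R^k$ in a cone of $Y$. This proves (1).

Now assume that $Y$ is asymptotically contractible and that $\rk Y=k$. For $s,t\in N$, put
$$\lambda(s,t)=\sup_{x\in\Gamma}d(\varphi(x,s),\varphi(x,t)).$$
This is at most $Ld(s,t)$. The supremum is attained, because distances are integers. We have to show that $\lambda$ is bounded.

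Suppose not. Choose $s_n,t_n\in N$ with $\lambda_n=\lambda(s_n,t_n)\to\infty$, and let $x_n$ attain the supremum. We apply Lemma \ref{l-main} to $f_n^0=f(\cdot,s_n)$ and $f_n^1=f(\cdot,t_n)$. The resulting maps $u_0,u_1:\R^k\to Z$ satisfy
$$d(u_0(0),u_1(0))=1.$$
Let $U=\{p\in\R^k\;|\;2\Lambda|p|<1\}$. If $u_0(p)=u_1(q)$, then $p=q$ by Lemma \ref{l-main}(3). On the other hand, $d(u_0(p),u_1(p))\geq1-2\Lambda|p|>0$ for $p\in U$. Therefore,
\begin{equation}\label{e-disj}
u_0(U)\cap u_1(\R^k)=\emptyset.
\end{equation}

Let $A'=A'(Z,k-1)$ be given by Lemma \ref{l-hom}. Choose $R$ so large that $\eta R>A'+1$ and the ball $B=B(0,R)\subset\R^k$ contains $U$ in its interior. By Lemma \ref{l-main}(2), the restrictions of $u_0$ and $u_1$ to $\partial B$ are homotopic inside the $A'$-neighborhood of $u_0(\partial B)$. Every point of this neighborhood has distance at least $\eta R-A'>1$ from $u_0(0)$, whereas $u_0(U)\subset B(u_0(0),1/2)$. So the homotopy avoids $u_0(U)$.

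Define $\Phi$ on the $k$-sphere $\partial(B\times[0,1])$ to be $u_i$ on $B\times\{i\}$, and to be this homotopy on $\partial B\times[0,1]$. Since $u_0$ is injective, \eqref{e-disj} shows that each point of $U\times\{0\}$ is the only point in its fiber. Lemma \ref{l-dim} gives $\rk Y\geq k+1$, a contradiction.

Thus $\lambda\leq M$ for some $M$. Fix $x\in\Gamma$ and $t_0\in N$. The map $\psi(x,\cdot)$ is $L$-Lipschitz. If $\psi(x,t)=z$, then $f(x,t)\in B(\varphi(x,t_0),M)\times\{z\}$. Hence the fibers of $\psi(x,\cdot)$ have at most $LV_Y(M)$ points, and (2) follows.
\qed

\subsection{Proof of Theorem \ref{t-1}}
Let $k=\rk X$, and let $Y$ be a graph quasi-isometric to $X'$. Then $Y$ is asymptotically contractible and $\rk Y=\rk X'$. By Lemma \ref{l-BN} and the hypothesis, there is a regular map
$$T^k\times\Z^a\to Y\times\Z^{a'}.$$
The tree $T$ is a Cayley graph of the free product of three groups of order two, which has exponential growth. So Theorem \ref{t-2}(1) gives $\rk X'\geq k$.

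If equality holds, then Theorem \ref{t-2}(2) gives an $L'$-regular map $\Z^a\to\Z^{a'}$ for some $L'$. Consequently $V_{\Z^a}(r)\leq L'V_{\Z^{a'}}(L'r)$ for all $r$, and $a\leq a'$.
\qed

\section{Busemann functions and horospheres}\label{sec-5}

Recall that $b$ is a Busemann function on $T$. Each vertex $x$ has one neighbor at which $b$ takes the value $b(x)-1$, called its {\it parent}, and two neighbors at which it takes the value $b(x)+1$, called its {\it children}. Two vertices of $\DL_k$ are adjacent if one is obtained from the other by moving one coordinate to its parent and another coordinate to a child. Throughout this section, $k\geq2$.

\subsection{Auxiliary lemmas}
We begin with the well-known fact that $\DL_k$ is connected and undistorted in $T^k$.

\begin{lem}\label{l-und}
For all $x,y\in\DL_k$, we have $d_{\DL_k}(x,y)\leq2d_{T^k}(x,y)$.
\end{lem}

\begin{proof}
Put $r=d_{T^k}(x,y)$. For $i=1,\dots,k-1$ in turn, move the $i$th coordinate along the geodesic from $x_i$ to $y_i$. At each step, keep the sum of the Busemann functions equal to zero by moving the last coordinate. This takes at most $r$ steps. The last coordinate ends at a vertex $z$ with $b(z)=b(y_k)$ and $d(z,y_k)\leq r$.

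The geodesic from $z$ to $y_k$ consists of $j$ steps to parents followed by $j$ steps to children, where $2j\leq r$. Follow it in the last coordinate, while the first coordinate makes $j$ steps to children and then returns to $y_1$.
\end{proof}

\begin{lem}\label{l-DL}
The $(k-1)$-sphere $P=\{p\in\R^k\;|\;|p|_1=1\}$, with the $\ell^1$-metric and the base point $e_1=(1,0,\dots,0)$, spreads in $\DL_k$.
\end{lem}

\begin{proof}
Fix $n$. Denote the given base vertex by $x=(x^1,\dots,x^k)\in\DL_k$, and put $m=\lceil\lambda_n\rceil$. Let $v_1$ be the $m$th ancestor of $x^1$, and let $v_i=x^i$ for $i\geq2$. Then $\sum_ib(v_i)=-m$.

For each $i$, we choose two rays $\gamma_i^+$ and $\gamma_i^-$ which start at $v_i$ and pass to a child at every step. The ray $\gamma_1^+$ is deterministic and satisfies $\gamma_1^+(m)=x^1$. In the other $2k-1$ rays, all choices of children are independent and uniform.

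For $t\in\Z^k$, write $t_i^\pm=\max\{\pm t_i,0\}$. If $|t|_1=m$, let $\sigma(t)\in T^k$ have $i$th coordinate $\gamma_i^+(t_i)$ when $t_i\geq0$, and $\gamma_i^-(-t_i)$ when $t_i\leq0$. Then $\sigma(t)\in\DL_k$ and $\sigma(me_1)=x$. By Lemma \ref{l-und},
\begin{equation}\label{e-lip}
d_{\DL_k}(\sigma(t),\sigma(s))\leq2|t-s|_1.
\end{equation}

Let $t\neq s$ with $|t|_1=|s|_1=m$. The $2k$ numbers $s_i^\pm-t_i^\pm$ add up to zero, and their absolute values add up to $|t-s|_1$. So $|s_1^+-t_1^+|\leq|t-s|_1/2$, and there is a pair $(i,\epsilon)\neq(1,+)$ with
$$l:=|s_i^\epsilon-t_i^\epsilon|\geq\frac{|t-s|_1}{4k}.$$
By symmetry, we may assume that $s_i^\epsilon>t_i^\epsilon$. Condition on all rays other than $\gamma_i^\epsilon$, and on the first $t_i^\epsilon$ steps of $\gamma_i^\epsilon$. Then $\sigma(t)$ is determined, while the $i$th coordinate of $\sigma(s)$ is uniformly distributed over $2^l$ vertices. Hence, for every relation $E$ on $\DL_k$,
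\begin{equation}\label{e-DL}
\PP\big[(\sigma(t),\sigma(s))\in E\big]\leq2^{-|t-s|_1/(4k)}\deg E.
\end{equation}

For $p\in P$, round each coordinate of $mp$ up or down so as to obtain $t(p)\in\Z^k$ with $|t(p)|_1=m$. Then $|t(p)-mp|_1\leq k$ and $t(e_1)=me_1$. Put $\sigma_n(p)=\sigma(t(p))$. Condition (S-1) is clear. Conditions (S-2) and (S-3) follow from \eqref{e-lip} and \eqref{e-DL}, with $C=3$ and $c=(\log2)/(8k)$.
\end{proof}

\subsection{Proof of Theorem \ref{t-3}}
Let $f:\DL_k\to Y\times D$ be regular. By Lemma \ref{l-DL}, we may apply Lemma \ref{l-main} to the sphere $P$ with $f_n^0=f_n^1=f$. We obtain a bilipschitz embedding of a $(k-1)$-sphere in an asymptotic cone of $Y$. Lemma \ref{l-dim} now gives $\rk Y\geq k$.
\qed

\subsection{Proof of Corollary \ref{c-1}}
The condition $\rk X\geq k$ is necessary by Theorem \ref{t-3}. Conversely, the inclusion $\DL_k\to T^k$ is injective and $2$-Lipschitz, and hence regular. If $\rk X\geq k$, then $T^k$ maps regularly to $X$ by Lemma \ref{l-BN}, and therefore also to $X\times D$.
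\qed

\end{document}
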